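\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lb}{\overline L}
\newcommand{\Mb}{\overline M}
\newcommand{\hh}{\widehat h}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

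\title[Abelian small points on curves]{Abelian small points for arbitrary adelic heights on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ferraguti and Pagano recently proved that the maximal abelian extension of a number field has the Bogomolov property for the canonical height of every rational map, which implies the conjecture of Andrews and Petsche. We prove that this holds for every semipositive adelic height on every curve. More precisely, only finitely many abelian points have small height, unless the height comes from the multiplicative group or from an elliptic curve with complex multiplication. No dynamical system is assumed to exist, and no condition is placed on ramification.

We deduce the Andrews--Petsche classification for sequences of rational maps drawn from a finite set, the finiteness of the abelian torsion specializations of a non-torsion section of a non-isotrivial elliptic surface, and a classification of the regular compact sets of capacity one for which the Fekete--Szeg\H{o} theorem can hold with abelian integers.

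The proof turns the congruences satisfied by abelian points at a prime $p$ into a quotient of the curve of degree exactly $p$. The quotients at different primes are compatible, and this forces a cover of bounded degree to have infinitely many automorphisms.
\end{abstract}

\maketitle

\section{Introduction}
The two classical constructions of abelian extensions, cyclotomy and complex multiplication, both adjoin to a number field the points of height zero on a curve. In both cases the remaining abelian points stay away from height zero. For the Weil height this is due to Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ}; for N\'eron--Tate heights see Baker--Silverman \cite{BS} and Ratazzi \cite{Rat}.

Curves carry many other heights with infinitely many small points. They come from rational maps, from sequences of maps, from families with a marked point and from compact sets of capacity one. It is natural to ask whether any of them gives a third construction of abelian extensions.

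For the canonical height of a polynomial, the expected negative answer is reflected in the conjecture of Andrews and Petsche \cite{AP}: an infinite backward orbit generates an abelian extension only for powers and Chebyshev polynomials. Ferraguti and Pagano \cite{FP1} proved several cases of this conjecture for unicritical polynomials, and developed their group-theoretic tools in the wider setting of polynomial sequences. Further cases follow from \cite{DZ,FOZ,Loo}. The conjecture was settled in 2026 by Ferraguti--Pagano \cite{FP2} and by Ji--Song--Xie \cite{JSX}. The first of these papers shows that a rational map over a number field $K$ has finitely many small points in $K^{\ab}$, unless it is a power, Chebyshev or CM Latt\`es map. G.-R.~Zhang \cite{GZ} then obtained the analogous finiteness on parameter spaces of polynomials.

The proofs in \cite{FP2,GZ} rely on the classification of the subvarieties invariant under split endomorphisms. For a general height, the closest earlier result is \cite[Theorem 1.10]{JSX}. It says that a variety with a generic sequence of small abelian points is a finite cover of an exceptional dynamical system, provided that the ramification of the sequence is bounded at each place outside a finite set. This hypothesis already fails for the roots of unity of order $n!$.

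In this paper we answer the question completely for curves. Curves are smooth, projective and geometrically connected, unless they are introduced as subvarieties of a surface.

\begin{definition}
An \emph{adelic height} on a curve $X$ is a function $h\colon X(\Qb)\to\mathbb R$ of the form $h=\lambda h_{\Lb}$. Here $\lambda>0$, and $\Lb$ is an ample line bundle over a number field, with a semipositive adelic metric in the sense of \cite{Zh}, such that $\Lb^2\ge 0$.
\end{definition}

The condition $\Lb^2\ge0$ holds whenever $h\ge 0$, and one can always reach $\Lb^2=0$ by adding a constant to $h$.

Let $G$ be $\Gm$ or an elliptic curve with complex multiplication over $\Qb$. We write $\overline G$ for its smooth compactification, and $\hh$ for the Weil or N\'eron--Tate height on $\overline G$. A \emph{special quotient} is a morphism $\varpi\colon\overline G\to X$ over $\Qb$ that identifies $X$ with $\overline G/U$, for a group $U$ of automorphisms of the algebraic group $G$. We call $h$ \emph{special} if $h\circ\varpi$ is a positive multiple of $\hh$ for some special quotient $\varpi$.

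\begin{theorem}\label{main}
Let $X$ be a curve over a number field $K$ and let $h$ be an adelic height on $X$. Then there exists $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item If $h$ is not special, the set $\{x\in X(K^{\ab}): h(x)<\varepsilon\}$ is finite.
\item If $h$ is special, every point of this set has height $0$. The set becomes infinite after a finite extension of $K$.
\end{enumerate}
\end{theorem}

Part (2) follows at once from \cite{AZ,Rat}, and the new content is part (1). It says that Zhang's lower bound for the essential minimum is strict over $K^{\ab}$, except in the two classical cases.

The proof begins as in \cite{FP2,JSX}. A Frobenius or inertia element $\sigma$ at $p$ makes the pairs $(x,\sigma x)$ satisfy a congruence, so Yuan's equidistribution theorem confines them to a correspondence. The idea of generating a finite equivalence relation from the Frobenius correspondence is due to \cite{JSX}, and correspondences attached to inertia appear in \cite{FP2,GZ}. The first new ingredient is that such a relation can be computed: its classes have $1$ or $p$ elements. We call this the \emph{degree $p$ principle} (Theorem \ref{principle}). It produces a quotient of $X$ of degree $p$, however deeply the points are ramified. The second new ingredient is a way to recover a group from these quotients, without any endomorphism of $X$.

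Our first application is to the sequences studied in \cite{FP1}, where there is no single map to iterate. Given a sequence $\FF=\{f_k\}_{k\ge1}$ of rational maps, a \emph{branch} is a sequence $\{\alpha_n\}_{n\ge0}$ in $\PP^1(\Qb)$ with $f_n(\alpha_n)=\alpha_{n-1}$.

\begin{theorem}\label{main: sequences}
Let $\FF$ take values in a finite set of rational maps of degree at least $2$ over $\Qb$. Let $\{\alpha_n\}$ be a branch with infinitely many distinct terms. The following are equivalent.
\begin{enumerate}
\item There is a number field $K$ such that every $\alpha_n$ lies in $\PP^1(K^{\ab})$.
\item For all large $n$ there are special quotients $\varpi_n\colon\overline G_n\to\PP^1$, taken from a finite list, and maps $\psi_n\colon G_n\to G_{n-1}$, each an isogeny followed by a torsion translation, such that
$$f_n\circ\varpi_n=\varpi_{n-1}\circ\psi_n\qquad\text{and}\qquad\alpha_n\in\varpi_n(G_{n,\mathrm{tors}}).$$
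\end{enumerate}
\end{theorem}

In particular, (2) holds for some branch whenever the dynamical Galois group $G_\infty(\FF,\alpha)$ is abelian and the tree of preimages contains infinitely many distinct points (Remark \ref{branch}).

We next obtain an elliptic counterpart of \cite[Theorem 1.3]{GZ}.

\begin{theorem}\label{main: surfaces}
Let $E\to B$ be a non-isotrivial elliptic surface over a number field $K$, and let $P$ be a non-torsion section. There exists $\varepsilon>0$ such that only finitely many $t\in B(K^{\ab})$ satisfy $\hh_{E_t}(P_t)<\varepsilon$. In particular, $P_t$ is torsion for only finitely many $t\in B(K^{\ab})$.
\end{theorem}

Finally, let $\mathcal E\subseteq\C$ be a compact set of capacity one, stable under complex conjugation. By the Fekete--Szeg\H{o} theorem, every neighbourhood of $\mathcal E$ contains infinitely many complete sets of conjugate algebraic integers. They can almost never be taken abelian.

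\begin{theorem}\label{main: capacity}
Suppose that the Green function of $\mathcal E$ is continuous. Let $K$ be a number field, and suppose that every neighbourhood of $\mathcal E$ contains all the $\Q$-conjugates of infinitely many algebraic integers of $K^{\ab}$. Then the polynomial hull of $\mathcal E$ is a disc of radius $1$ or a segment of length $4$.
\end{theorem}

We close by noting two limits of these results. We give no effective value of $\varepsilon$. Also, \cite[Theorem 1.10]{JSX} holds in every dimension, while we remove its ramification hypothesis only in dimension one.

\section{The degree \texorpdfstring{$p$}{p} principle}
This section has three parts. We first collect what we need about adelic heights. We then convert abelian congruences into correspondences. In the last part we prove the principle and apply it to abelian points.

\subsection{Adelic heights}
Heights and intersection numbers are normalized so as to be independent of the ground field. For a function on $X(\Qb)$, the symbol $\liminf$ refers to the complements of finite sets. A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms. We shall use the following results.

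\begin{theorem}\label{tools}
Let $X$ be a curve over a number field.
\begin{enumerate}[(a)]
\item \cite[Theorem 1.10]{Zh} If $\Lb$ is an ample line bundle on $X$ with a semipositive adelic metric, then
$$\inf h_{\Lb}\le\frac{\Lb^2}{2\deg L}\le\liminf h_{\Lb}.$$
\item \cite[Theorem 3.2]{YZ1} If $\Mb$ is a $\Q$-linear combination of such bundles and $\deg M=0$, then $\Mb^2\le0$. If equality holds, then $h_{\Mb}$ is constant.
\item \cite[Theorem 3.1]{Yua}, \cite{CL} Let $V$ be a geometrically integral projective variety of dimension $n$ over a number field. Let $\Mb$ be ample and semipositive, with $\Mb^{n+1}=0$. At every place $v$, the Galois orbits of a generic sequence with $h_{\Mb}\to0$ equidistribute on the analytic space of $V$ to the probability measure proportional to $c_1(\Mb)_v^n$.

If $v$ is finite and the metric comes from an ample bundle on a normal model, this measure is a combination, with positive coefficients, of the Dirac masses attached to the components of the special fibre.
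\end{enumerate}
\end{theorem}

We regard $\Lb$ as part of the data of an adelic height $h=\lambda h_{\Lb}$, and we put $\deg h=\lambda\deg L$. A \emph{small sequence} for $h$ is a sequence of distinct points along which $h\to0$. If one exists, then $\Lb^2=0$ and $\liminf h=0$ by (a).

For adelic heights $h,h'$ of degree $1$ on $X$, define $d(h,h')\ge0$ by
$$d(h,h')^2=-\left(\frac{\Lb}{\deg L}-\frac{\Lb'}{\deg L'}\right)^2.$$
By (b), $d$ satisfies the triangle inequality. On $\PP^1$ this distance was studied by Fili \cite{Fil}.

\begin{lemma}\label{distance}
Let $h,h'$ be adelic heights of degree $1$, each having a small sequence. Then
$$4\inf(h+h')\le d(h,h')^2\le4\liminf(h+h'),$$
and $d(h,h')=0$ implies $h=h'$. In particular, two adelic heights with a common small sequence are proportional.
\end{lemma}
\begin{proof}
Both self-intersections vanish, so $d(h,h')^2$ is the self-intersection of the bundle $\Lb/\deg L+\Lb'/\deg L'$, which has degree $2$. The inequalities are then Theorem \ref{tools}(a). If $d(h,h')=0$, then $h-h'$ is constant by (b), and the constant is $\liminf h-\liminf h'=0$.
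\end{proof}

Adelic heights pull back along finite morphisms. They also descend.

\begin{lemma}\label{descent}
Let $\pi\colon X\to X'$ be a finite morphism of curves over $K$, and let $h$ be an adelic height defined over $K$. If $h=h'\circ\pi$ for a function $h'$, then $h'$ is an adelic height defined over $K$.
\end{lemma}
\begin{proof}
Put $n=\deg\pi$ and let $\overline N$ be the norm of $\Lb$. This is the Deligne pairing in relative dimension zero, so it is again semipositive \cite[Theorem 4.1.3]{YZ2}. It has degree $\deg L$, and $\lambda h_{\overline N}=nh'$. Theorem \ref{tools}(b) and the projection formula give
$$0\ge(\pi^*\overline N-n\Lb)^2=n^2\Lb^2-n\overline N^2.$$
Hence $\overline N^2\ge0$.
\end{proof}

\subsection{Congruences and correspondences}
For the rest of this section, $X$ and $h$ are defined over $K$, and $h$ has a small sequence. Embed $X$ in a projective space by a power of $L$. We call a prime $\mathfrak p$ of $K$ \emph{good} for $(X,h)$ if:
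\begin{itemize}
\item $K_{\mathfrak p}=\Q_p$ with $p\ge3$;
\item the closure $\XX$ of $X$ over $\mathcal O_{K,\mathfrak p}$ is smooth, with geometrically connected special fibre;
\item the metric at $\mathfrak p$ comes from $(\XX,\mathcal O(1))$.
\end{itemize}
All but finitely many primes of degree one are good, so there are infinitely many good primes.

Fix a good prime and an embedding $\Qb\to\C_p$ above it. For points of projective space over a valued extension of $(K,|\cdot|_{\mathfrak p})$, put
$$\delta(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\max_i|x_i|\cdot\max_j|y_j|}.$$
This is an ultrametric distance. Let $\Phi$ be the map that raises each coordinate to the $p$-th power. For $\Psi\in\{\id,\Phi\}$ and $r\in\{1,\frac1{p-1}\}$, let $Z(\Psi,r)$ be the set of pairs in $X(\Qb)^2$ all of whose $K$-conjugates $(x,y)$ satisfy
\begin{equation}\label{tube}
\delta(y,\Psi(x))\le p^{-r}.
\end{equation}
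The next lemma is the congruence of \cite{AD,AZ}.

\begin{lemma}\label{congruence}
Let $E/K$ be a finite abelian extension. There exists $\sigma\in\gal(E/K)$ such that:
\begin{enumerate}
\item if $E$ is unramified at $\mathfrak p$, then $(x,\sigma x)\in Z(\Phi,1)$ for all $x\in X(E)$;
\item if $E$ is ramified at $\mathfrak p$, then $\sigma\ne1$ and $(x,\sigma x)\in Z(\id,\frac1{p-1})$ for all $x\in X(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the local Kronecker--Weber theorem there is a least $m\ge0$ with $E\subseteq\Q_p^{\mathrm{nr}}(\zeta_{p^m})$. If $m=0$, take the Frobenius.

If $m\ge1$, take an automorphism $\sigma$ of $\Q_p^{\mathrm{nr}}(\zeta_{p^m})$ over $\Q_p^{\mathrm{nr}}(\zeta_{p^{m-1}})$ that is non-trivial on $E$. It multiplies $\zeta_{p^m}$ by a $p$-th root of unity. The ring of integers is $\mathbb Z_p^{\mathrm{nr}}[\zeta_{p^m}]$, so $|\sigma a-a|\le p^{-1/(p-1)}$ for every integral $a$.

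In both cases \eqref{tube} holds for all pairs $(x,\sigma x)$ with $x\in X(E)$. Since $\gal(E/K)$ is abelian, a conjugate of such a pair has the same form.
\end{proof}

\begin{lemma}\label{nondense}
There is $\varepsilon>0$ such that the pairs $(x,y)\in Z(\Psi,r)$ with $|h(x)|+|h(y)|<\varepsilon$ are not Zariski dense in $X\times X$.
\end{lemma}
\begin{proof}
Otherwise $Z(\Psi,r)$ contains a generic sequence whose height with respect to $\Mb=\mathrm{pr}_1^*\Lb+\mathrm{pr}_2^*\Lb$ tends to $0$. We have $\Mb^3=6\Lb^2\deg L=0$. By Theorem \ref{tools}(c), the Galois orbits equidistribute to the Dirac mass attached to the special fibre of $\XX\times\XX$. The continuous function $\delta(y,\Psi(x))$ equals $1$ at that point, but it is at most $p^{-r}$ on the orbits. This is a contradiction.
\end{proof}

\begin{lemma}\label{curves}
Let $C\subseteq X\times X$ be an integral curve over $K$ that dominates both factors. Suppose that $C$ contains distinct pairs $(x_n,y_n)\in Z(\Psi,r)$ with $h(x_n),h(y_n)\to0$. Then:
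\begin{enumerate}
\item every point of $C$, over every valued extension of $(K,|\cdot|_{\mathfrak p})$, satisfies \eqref{tube};
\item $\deg(\mathrm{pr}_2|_C)=e\deg(\mathrm{pr}_1|_C)$, and $h(y)=e\,h(x)$ on $C(\Qb)$, where $e=1$ if $\Psi=\id$ and $e=p$ if $\Psi=\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
View the normalization of $C$ as a curve over its field of constants. On it, $h\circ\mathrm{pr}_1$ and $h\circ\mathrm{pr}_2$ have a common small sequence. By Lemma \ref{distance} they are proportional, and $\mathrm{pr}_1^*\Lb\cdot\mathrm{pr}_2^*\Lb=0$. Hence Theorem \ref{tools}(c) applies to $\mathrm{pr}_1^*\Lb+\mathrm{pr}_2^*\Lb$, at every place above $\mathfrak p$.

Let $\mathcal C$ be the normalization of the closure of $C$ in $\XX\times\XX$. The bundle $\mathcal O(1,1)$ is ample on $\mathcal C$, and \eqref{tube} is a closed condition. So \eqref{tube} holds at the valuation attached to each component of the special fibre of $\mathcal C$. Consequently the sections
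$$p^{-1}\bigl(y_i\Psi(x)_j-y_j\Psi(x)_i\bigr)^{1/r}$$
have no pole along any prime divisor of $\mathcal C$. Since $\mathcal C$ is normal they are regular, and since it is proper (1) follows.

In particular, the special fibre of the closure of $C$ is supported on the diagonal if $\Psi=\id$, and on the graph of Frobenius if $\Psi=\Phi$. On that curve the degree of $\mathcal O(0,1)$ is $e$ times the degree of $\mathcal O(1,0)$. By flatness the same holds on $C$. The two proportional heights are in the ratio of their degrees, which proves (2).
\end{proof}

\subsection{The principle}
Let $\RR(r)$ be the union of all integral curves $C\subseteq X\times X$ over $K$ such that $C(\Qb)\subseteq Z(\id,r)$ and $h(x)=h(y)$ on $C(\Qb)$.

\begin{theorem}[Degree $p$ principle]\label{principle}
There is a finite morphism of curves $\psi\colon X\to Y$ over $K$ such that $\RR(r)=\{(x,y):\psi(x)=\psi(y)\}$. If $r=1$, then $\deg\psi=1$. If $r=\frac1{p-1}$, then $\deg\psi\in\{1,p\}$.
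\end{theorem}
\begin{proof}
\emph{Step 1: $\RR(r)$ is a finite equivalence relation.} Since $h$ is non-constant, each curve $C$ in the definition surjects onto both factors. Lifting a small sequence of $X$, we see that $C$ contains infinitely many of the pairs in Lemma \ref{nondense}. So there are finitely many such curves, and Lemma \ref{curves} applies to each of them.

The set $\RR(r)$ contains the diagonal and is symmetric. The composite of two of its curves is the image of a fibre product of finite flat covers of $X$, hence a union of curves. These curves belong to $\RR(r)$ because $\delta$ is ultrametric. Thus $\RR(r)$ is transitive.

\emph{Step 2: the quotient.} Put $F=K(X)$, and let $\eta\in X(\overline F)$ be the generic point. Its equivalence class $\Omega$ is a finite set of $K$-embeddings $y\colon F\to\overline F$. Put
$$N=\#\Omega,\qquad F'=\{a\in F: y(a)=a\text{ for all }y\in\Omega\}.$$
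If $g\in\Aut(\overline F/K)$ satisfies $g\eta\in\Omega$, then $g\Omega=\Omega$. Such a $g$ fixes, for each $a\in F$, the polynomial
$$P_a(T)=\prod_{y\in\Omega}(T-y(a)).$$
These automorphisms include $\gal(\overline F/F)$ and an extension of each $y\in\Omega$. Hence $P_a\in F'[T]$ and $[F:F']\le N$. It follows that $[F:F']=N$ and that $\Omega$ is the set of all $F'$-embeddings of $F$.

Let $\psi\colon X\to Y$ correspond to $F'\subseteq F$. The closed sets $\RR(r)$ and $X\times_YX$ have the same fibre over $\eta$, and all their components dominate $X$. So they are equal.

\emph{Step 3: the degree.} Let $w$ be the valuation of $F$ attached to the special fibre of $\XX$, with $w(p)=1$, and extend it to $\overline F$. Let $\mathcal O$ and $\mathcal O'$ be its valuation rings in $F$ and $F'$. Both have $p$ as a uniformizer.

An element of $\mathcal O$ is a quotient of two integral polynomials in affine coordinates, with the denominator a unit. Therefore Lemma \ref{curves}(1) gives
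\begin{equation}\label{close}
w(y(a)-a)\ge r\qquad(a\in\mathcal O,\ y\in\Omega).
\end{equation}
So for $a\in\mathcal O$ the polynomial $P_a$ lies in $\mathcal O'[T]$ and reduces to $(T-\overline a)^N$. Thus $\mathcal O$ is the integral closure of $\mathcal O'$ in $F$, and it is free of rank $N$. The residue extension $k/k'$ has degree $N$ and is purely inseparable, so $N=p^j$ for some $j\ge0$.

As $k$ is a function field in one variable over $\mathbb F_p$, we have $k'=k^{p^j}$, and $k=k'(\overline t)$ for any $t\in\mathcal O$ with $\overline t\notin k^p$. Then $1,t,\dots,t^{N-1}$ is an $\mathcal O'$-basis of $\mathcal O$, and $w(\sum c_it^i)=\min w(c_i)$ for $c_0,\dots,c_{N-1}\in\mathcal O'$.

We now estimate $P_t'(t)$ in two ways. Its coefficient of $t^{N-1}$ is $N$, so its valuation is at most $j$. It also equals $\prod_{y\ne\eta}(t-y(t))$, so by \eqref{close} its valuation is at least $(N-1)r$. Hence
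$$(p^j-1)r\le j.$$
For $r=1$ this forces $j=0$, because $p\ge3$. For $r=\frac1{p-1}$ it reads $1+p+\dots+p^{j-1}\le j$, so $j\le1$.
\end{proof}

Here is the arithmetic form of the principle.

\begin{corollary}\label{arithmetic}
Let $E_n/K$ be finite abelian extensions, let $\sigma_n$ be given by Lemma \ref{congruence}, and let $x_n\in X(E_n)$ be a small sequence. After passing to a subsequence, the following hold.
\begin{enumerate}
\item If every $E_n$ is unramified at $\mathfrak p$, there is a morphism $\varphi\colon X\to X$ over $K$, of degree $p$, with $h\circ\varphi=ph$ and $\varphi(x_n)=\sigma_nx_n$.
\item If every $E_n$ is ramified at $\mathfrak p$, the pairs $(x_n,\sigma_nx_n)$ lie on a single component of $\RR(\frac1{p-1})$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemmas \ref{congruence} and \ref{nondense}, we may assume that all the pairs lie on one integral curve $C$ over $K$. Each point has finitely many conjugates, so $C$ dominates both factors. In the ramified case, Lemma \ref{curves} now gives (2).

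In the unramified case, let $(x,y)$ and $(x,y')$ be points of $C$. Lemma \ref{curves} gives $h(y)=ph(x)=h(y')$ and $\delta(y,y')\le p^{-1}$. The pairs $(y,y')$ obtained in this way form a union of curves defined over $K$. So they lie in $\RR(1)$, which is the diagonal. Hence $C$ is the graph of a morphism $\varphi$, and Lemma \ref{curves}(2) gives the stated properties.
\end{proof}

\section{From quotients to groups}
In this section we prove Theorem \ref{main}. Until the final proof, $X$ and $h$ are defined over $K$, and $\{x_n\}$ is a small sequence in $X(K^{\ab})$. The first step is to compare the quotients of $X$ with those of a curve below it.

\begin{proposition}\label{square}
Let $\pi\colon X\to X'$ be a morphism of degree $N$ over $K$, with $h=h'\circ\pi$. Let $\mathfrak p$ be good for both $(X,h)$ and $(X',h')$, with $p>N$. Then there is a commutative diagram of curves over $K$
\begin{equation}\label{diagram}
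\begin{CD}
X @>{\psi}>> Y\\
@V{\pi}VV @VV{\beta}V\\
X' @>{\psi'}>> Y'
\end{CD}
\end{equation}
in which $\deg\psi=\deg\psi'=p$ and $h'$ is constant on the fibres of $\psi'$.
\end{proposition}
\begin{proof}
By Lemma \ref{descent}, $h'$ is an adelic height. Put $E_n=K(x_n)$ and $x_n'=\pi(x_n)$. Passing to a subsequence, we may assume that the $x'_n$ are distinct, and that the $E_n$ are all unramified or all ramified at $\mathfrak p$. We apply Corollary \ref{arithmetic} to $x_n$ and then to $x_n'$, with the same $E_n$ and $\sigma_n$.

In the unramified case we obtain endomorphisms $\varphi$ and $\varphi'$ of degree $p$. The maps $\pi\circ\varphi$ and $\varphi'\circ\pi$ both send $x_n$ to $\sigma_nx'_n$, so they are equal. Take $\psi=\varphi$, $\psi'=\varphi'$ and $\beta=\pi$.

In the ramified case, let $\psi$ and $\psi'$ be given by Theorem \ref{principle} with $r=\frac1{p-1}$. Let $C$ be the component containing the pairs $(x_n,\sigma_nx_n)$. It is not the diagonal, because $\sigma_n$ is non-trivial on $K(x_n)$. Hence $\deg\psi=p$.

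The functions $a\in K(X)$ with $a\circ\mathrm{pr}_1=a\circ\mathrm{pr}_2$ on $C$ form a proper subfield containing $K(Y)$. Since $p$ is prime, this subfield is $K(Y)$. It contains $K(Y')$, because $\psi'(x_n')=\psi'(\sigma_nx_n')$ for all $n$. This defines $\beta$. Finally, $p$ divides $N\deg\psi'$, so $\deg\psi'=p$.
\end{proof}

Such diagrams severely restrict the monodromy of $\pi$. The Riemann--Hurwitz count below follows an argument of Pakovich \cite{Pak}.

\begin{lemma}\label{closure}
Let $\pi\colon X\to X'$ be a morphism of curves over $\Qb$, of degree $N$ coprime to $30$. Suppose that, for infinitely many primes $p$, it fits in a diagram \eqref{diagram} with $\deg\psi=\deg\psi'=p$. Then the Galois closure of $\pi$ has degree at most $60$ over $X$.
\end{lemma}
\begin{proof}
Let $s$ be the number of branch points of $\pi$, and take such a prime $p$ larger than $N$ and than $42(2g(X')+s)$. As $p$ and $N$ are coprime, $X'\times_{Y'}Y$ is irreducible, with normalization $X$. As $p\nmid N!$, the Galois closure of $\beta$ is linearly disjoint from $X'$ over $Y'$. So $\pi$ and $\beta$ have the same monodromy group $\Gamma$, with the same point stabilizer $U$.

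For a branch point $b$ of $\beta$, let $m_b$ be the least common multiple of the ramification indices of $\beta$ above $b$. Let $a\in\psi'^{-1}(b)$ be a point that is not a branch point of $\pi$. For each $y\in\beta^{-1}(b)$ there is a point of $X$ above $(a,y)$, and it is unramified over $a$. Hence $m_b$ divides the ramification index of $\psi'$ at $a$. So there are at most $p/m_b$ such points $a$. The Riemann--Hurwitz formula for $\psi'$ now gives
$$2g(X')-2\ge p\kappa-s,\qquad\text{where }\kappa=2g(Y')-2+\sum_b\Bigl(1-\frac1{m_b}\Bigr).$$
A positive number of the form $\kappa$ is at least $1/42$. By the choice of $p$, we get $\kappa\le0$. The Galois closure of $\beta$ has genus $1+\kappa\#\Gamma/2$, so $\Gamma$ acts faithfully on a curve of genus at most $1$.

By the classification of such groups, $\Gamma$ has an abelian normal subgroup $T$ whose index lies in $\{1,2,3,4,6,12,24,60\}$. This index is coprime to $N=[\Gamma:U]$, so $\Gamma=TU$. Then $U\cap T$ is normal in $\Gamma$, and it is trivial because $\Gamma$ acts faithfully on $\Gamma/U$. Thus $\#U=[\Gamma:T]\le60$.
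\end{proof}

We can now find the group. We write its law additively, also when it is $\Gm$.

\begin{proposition}\label{group}
There exist a group $G$, equal to $\Gm$ or to an elliptic curve with complex multiplication, and a Galois cover $\varpi\colon\overline G\to X$ over $\Qb$, with the following properties.
\begin{enumerate}
\item The Galois group $U$ of $\varpi$ preserves $G$ and contains no non-trivial translation.
\item The height $h\circ\varpi$ is invariant under translation by an infinite subgroup $T\subseteq G_{\mathrm{tors}}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $X_0=X$. Applying Proposition \ref{square} repeatedly, and each time keeping the map $\psi'$, we construct a tower
$$X=X_0\longrightarrow X_1\longrightarrow X_2\longrightarrow\cdots$$
over $K$, with steps of prime degrees $5<p_1<p_2<\cdots$, such that $h$ descends to every $X_i$. Let $\pi_i\colon X\to X_i$ be the composite. By Proposition \ref{square} again, each $\pi_i$ satisfies the hypothesis of Lemma \ref{closure}.

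The Galois closures of $\Qb(X)/\Qb(X_i)$ therefore form an increasing sequence of fields of degree at most $60$ over $\Qb(X)$. For all large $i$ they coincide with the function field of a single curve $W$. Let $\varpi\colon W\to X$ be the resulting cover, and put $U=\gal(W/X)$ and $\Gamma_i=\gal(W/X_i)$. The groups $\Gamma_i$ increase, they have order $p_1\cdots p_i\,\#U$, and they preserve $h\circ\varpi$.

In particular $\Aut(W)$ is infinite, so $W$ has genus at most $1$. If the genus is $1$, put $G=W$, with any origin. If the genus is $0$, then for large $i$ the group $\Gamma_i$ is cyclic or dihedral, and it preserves a unique pair of points. This pair does not depend on $i$, and we let $G\cong\Gm$ be its complement.

In both cases the translations in $\Gamma_i$ form an abelian normal subgroup $T_i$, of index dividing $4$ or $6$. As at the end of the proof of Lemma \ref{closure}, we get $\Gamma_i=T_i\rtimes U$. Hence $\#T_i=p_1\cdots p_i$. This proves (1), and (2) with $T=\bigcup_iT_i$.

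Suppose finally that $G$ is an elliptic curve, and let $K_1\supseteq K$ be a number field over which $G$ and $\varpi$ are defined. The group $T_i$ consists of all translations that preserve $\pi_i\circ\varpi$, so it is stable under $\gal(\Qb/K_1)$. Thus $G$ has a $K_1$-rational subgroup of order $p_i$ for every $i$. An elliptic curve without complex multiplication has such a subgroup for only finitely many primes \cite[IV.2.1]{Ser}.
\end{proof}

It remains to identify the height. We use the following consequence of \cite[Theorem 1.1]{AZ} and \cite[Th\'eor\`eme 1.1]{Rat}.

\begin{theorem}\label{gap}
Let $G$ be $\Gm$ or an elliptic curve with complex multiplication over a number field $K$, and let $D\ge1$. Then $\hh$ has a positive lower bound on the non-torsion points of $G$ of degree at most $D$ over $K^{\ab}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We may enlarge $K$, since $K^{\ab}\subseteq K_1^{\ab}$ for every finite extension $K_1/K$.

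Suppose that $h$ is special. Enlarge $K$ so that $G$, its endomorphisms and $\varpi$ are defined over $K$. Points of $X(K^{\ab})$ lift to points of degree at most $6$ over $K^{\ab}$, and $G_{\mathrm{tors}}\subseteq G(K^{\ab})$. So (2) follows from Theorem \ref{gap}.

For (1), suppose that the set in question is infinite for every $\varepsilon>0$. Since $\liminf h\ge0$, there is a small sequence $\{x_n\}$ in $X(K^{\ab})$. We must show that $h$ is special. Take $G,\varpi,U,T$ from Proposition \ref{group}, and enlarge $K$ so that $G$ and $\varpi$ are defined over it. After discarding finitely many terms, choose $y_n\in G(\Qb)$ above $x_n$.

Scale $H=h\circ\varpi$ and $\hh$ to have degree $1$. For $y\in G(\Qb)$ put $\hh_y(z)=\hh(z-y)$. This is an adelic height with a small sequence. On the infinite set $y_n+T$, the function $H+\hh_{y_n}$ has the constant value $H(y_n)$. By Lemma \ref{distance},
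\begin{equation}\label{limit}
d(H,\hh_{y_n})^2\le4H(y_n)\longrightarrow0.
\end{equation}
On the other hand, $\hh_y+\hh_{y'}\ge\frac12\hh(y-y')$ everywhere. So Lemma \ref{distance} and the triangle inequality give
$$2\hh(y_n-y_m)\le d(\hh_{y_n},\hh_{y_m})^2\longrightarrow0\qquad(n,m\to\infty).$$
The points $y_n-y_m$ have bounded degree over $K^{\ab}$. By Theorem \ref{gap}, there is $m$ such that $y_n-y_m$ is torsion for all $n\ge m$. For these $n$ we have $d(\hh_{y_n},\hh_{y_m})=0$. Then \eqref{limit} gives $d(H,\hh_{y_m})=0$, that is, $H=\hh_{y_m}$. Taking $y_m$ as the origin, we get $H=\hh$.

The group $U$ now preserves $\hh$, hence the set of torsion points. It contains no non-trivial translation, so it is cyclic. If it is non-trivial, it is generated by a map $z\mapsto uz+b$, where $u\ne1$ is an automorphism of $G$ and $b$ is torsion. This map fixes a torsion point. Moving the origin there leaves $\hh$ unchanged and makes $\varpi$ a special quotient.
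\end{proof}

\section{Sequences of rational maps}
This section contains the proof of Theorem \ref{main: sequences}. We begin by describing the morphisms between special heights.

\begin{lemma}\label{lift}
Let $h$ and $h'$ be special heights on $X$ and $X'$, with special quotients $\varpi\colon\overline G\to X$ and $\varpi'\colon\overline G'\to X'$. Let $f\colon X\to X'$ be a finite morphism such that $h'\circ f$ is proportional to $h$. Then $f\circ\varpi=\varpi'\circ\psi$, where $\psi\colon G\to G'$ is an isogeny followed by a torsion translation.
\end{lemma}
\begin{proof}
Let $D$ be a component of the curve $f(\varpi(z))=\varpi'(z')$ in $G\times G'$. It dominates both factors. If $(z,z')\in D$ and $z$ is torsion, then $\hh(z')=0$, so $z'$ is torsion. By the Manin--Mumford theorem for semiabelian varieties \cite{Hin}, $D$ is a torsion translate of a connected algebraic subgroup $D_0$.

If $(0,s)\in D_0$, then translation by $s$ preserves $\varpi'$, and so $s=0$. Hence $D_0$ is the graph of an isogeny.
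\end{proof}

Taking $h=h'=\hh_f$, we see that Theorem \ref{main} contains \cite[Theorem 1.1]{FP2}. For a sequence of maps there is no single height for which the branch is small, so we work with a compact family of heights.

\begin{proof}[Proof of Theorem \ref{main: sequences}]
Assume (2). The torsion points of finitely many groups $G_n$ are abelian over a common number field, and (1) follows.

Assume (1). Let $\mathcal S$ be the finite set of maps, and enlarge $K$ so that they are defined over it. Let $\Sigma=\mathcal S^{\mathbb N}$ be the compact space of sequences $g=(g_1,g_2,\dots)$, with shift $S$. Following Kawaguchi \cite{Kaw}, put
$$\hh_g=\lim_{m\to\infty}\frac{\hh\circ g_m\circ\dots\circ g_1}{\deg(g_m\circ\dots\circ g_1)},$$
where $\hh$ is the Weil height. By Tate's telescoping argument, the corresponding metrics converge uniformly at each place, and they are standard at almost all places. So $\hh_g$ is a non-negative adelic height of degree $1$. The same argument shows that $\hh_g-\hh$ is bounded independently of $g$, that $g\mapsto\hh_g-\hh$ is continuous for the uniform norm, and that
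$$\hh_{Sg}\circ g_1=\deg(g_1)\,\hh_g.$$

Put $g^{(n)}=(f_n,f_{n-1},\dots,f_1,f_1,f_1,\dots)$. Then $Sg^{(n)}=g^{(n-1)}$, and so $\hh_{g^{(n)}}(\alpha_n)\to0$. In particular the $\alpha_n$ have bounded Weil height. The fields $K(\alpha_n)$ increase, so Northcott's theorem gives $[K(\alpha_n):K]\to\infty$.

Let $\Sigma'$ be the set of limits of convergent subsequences of $\{g^{(n)}\}$. It is compact and stable under $S$. For each $g\in\Sigma'$, some subsequence of the branch is a small sequence for $\hh_g$. By Theorem \ref{main}, $\hh_g$ is special.

\emph{Claim: the map $g\mapsto\hh_g$ is locally constant on $\Sigma'$.} Given $g\in\Sigma'$, take $\varepsilon$ from Theorem \ref{main}(2). Let $g'\in\Sigma'$ satisfy $|\hh_g-\hh_{g'}|<\varepsilon/2$. Along an abelian small sequence for $\hh_{g'}$ we eventually have $\hh_g<\varepsilon$, hence $\hh_g=0$. By Lemma \ref{distance}, $\hh_g=\hh_{g'}$. This proves the claim.

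By compactness, there is $m$ such that, for $g\in\Sigma'$, the height $\hh_g$ depends only on the first $m$ entries of $g$. In particular, finitely many heights occur. For all large $n$, some $\gamma^{(n)}\in\Sigma'$ agrees with $g^{(n)}$ in the first $m+1$ entries. Put $h_n=\hh_{\gamma^{(n)}}$. The sequences $S\gamma^{(n)}$ and $\gamma^{(n-1)}$ agree in the first $m$ entries, so
$$h_{n-1}\circ f_n=\deg(f_n)\,h_n.$$

Choose a special quotient for each of the finitely many heights $h_n$. Lemma \ref{lift} provides the maps $\psi_n$. The last relation also gives $h_n(\alpha_n)\to0$, so $h_n(\alpha_n)=0$ for large $n$, by Theorem \ref{main}(2). Since the degrees of the $\alpha_n$ tend to infinity, $\alpha_n$ eventually lies outside $\varpi_n(\overline G_n\setminus G_n)$. It is therefore the image of a torsion point.
\end{proof}

\begin{remark}\label{branch}
Let $\FF$ be as above, and let $\alpha\in\PP^1(K)$. Suppose that the tree $T_\infty(\FF,\alpha)$, formed by the preimages of $\alpha$ under the maps $f_1\circ\dots\circ f_n$, contains infinitely many distinct points. Then so does one of its branches.

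Indeed, the nodes have bounded height, so some node has degree at least $3$ over $K$. For a set $A$ of at least three points, Riemann--Hurwitz gives $\#f_k^{-1}(A)-2\ge2(\#A-2)$. Applying this repeatedly to the Galois orbit of the node, we find infinitely many distinct points above the node, and hence one of larger degree. Iterating produces the branch. So Theorem \ref{main: sequences} applies whenever the Galois group $G_\infty(\FF,\alpha)$ of such a tree is abelian.
\end{remark}

\section{Elliptic surfaces and sets of capacity one}
For the two remaining applications, it suffices to decide when the relevant height is special.

\begin{proof}[Proof of Theorem \ref{main: surfaces}]
The section has positive canonical height on the generic fibre. By DeMarco--Mavraki \cite[Theorem 1.1]{DM}, there is an adelic height on $B$ that equals $\hh_{E_t}(P_t)$ at every $t$ with smooth fibre. By Theorem \ref{main}, it is enough to show that this height is not special.

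Suppose that it is, and pull back $E$ and $P$ to $\overline G$. Then $P_z$ is torsion for all but finitely many $z\in G_{\mathrm{tors}}$. Hence, for each $s\in G_{\mathrm{tors}}$, the points $P_z$ and $P_{z+s}$ are simultaneously torsion for infinitely many $z$. Masser and Zannier \cite{MZ} proved that this cannot happen for non-torsion sections of two non-isogenous elliptic schemes over a curve defined over $\Qb$. So the generic fibres of $E$ and of its translate by $s$ are geometrically isogenous, say by a cyclic isogeny of degree $N(s)$.

The pair $(j(z),j(z+s))$ then defines a non-constant map $\overline G\to X_0(N(s))$. Thus $X_0(N(s))$ has genus at most $1$, and $N(s)$ is bounded independently of $s$. Each modular equation has finitely many roots, so only finitely many functions $j(z+s)$ occur. Therefore $j$ is invariant under infinitely many translations, and it is constant. This contradicts the hypothesis on $E$.
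\end{proof}

\begin{proof}[Proof of Theorem \ref{main: capacity}]
Define a height $h$ on $\PP^1_\Q$ by using the Green function of $\mathcal E$ at the archimedean place and $\log^+|x|_p$ at each prime. It is a non-negative adelic height. We have $h(\infty)=0$, because $\mathcal E$ has capacity one. The hypothesis provides a small sequence in $K^{\ab}$, so $h$ is special by Theorem \ref{main}. Let $\varpi\colon\overline G\to\PP^1$ be the special quotient.

Apply Theorem \ref{tools}(c), over a field of definition of $\varpi$, to the torsion points of $G$ and to their images. It shows that the equilibrium measure of $\mathcal E$ is the image under $\varpi$ of the Haar measure of the maximal compact subgroup of $G(\C)$. The equilibrium measure has compact support in $\C$. Hence $G=\Gm$, and $\varpi$ has no pole on the unit circle.

Since $h(\infty)=0$, the poles of $\varpi$ have Weil height zero, so they lie in $\{0,\infty\}$. Up to replacing $z$ by $z^{-1}$, we conclude that
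$$\varpi(z)=c+uz\qquad\text{or}\qquad\varpi(z)=c+u(z+z^{-1}).$$
So $\mathcal E$ has the same equilibrium measure, and hence the same Green function, as a disc of radius $|u|$ or a segment of length $4|u|$. Comparing capacities gives $|u|=1$. The polynomial hull of $\mathcal E$ is the zero set of this Green function, and the theorem follows.
\end{proof}

\end{document}
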